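# The P=C conjecture for del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the perverse and Chern filtrations agree, in all cohomological degrees, on fine moduli spaces of one-dimensional sheaves on a del Pezzo surface. For $\mathbb P^2$ this is the global $P=C$ conjecture of Kononov, Lim, Moreira and Pi. The main step bounds the Chern degree of the diagonal. It uses the Fourier–Mukai transform of an anticanonical curve to resolve a family of Abel–Jacobi twists.

## 1. Introduction

### 1.1. The result

Let $S$ be a complex del Pezzo surface with a polarization $H$. Let $\beta$ be a class such that $B=|\beta|$ contains an integral curve; every ample class qualifies. Let $M$ be the moduli space of $H$-semistable pure one-dimensional sheaves with $c_1=\beta$ and Euler characteristic $\chi$. We assume that all these sheaves are stable and that there is a universal sheaf $\mathbb F$ on $S\times M$. Both conditions hold if $\gcd(\beta\cdot H,\chi)=1$. Put
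$$w=-K_S\cdot\beta,\qquad g=\tfrac12\beta(\beta+K_S)+1 .$$
Then $M$ is smooth and projective, and
$$N:=\dim M=\beta^2+1=2g+w-1,\qquad \dim B=g+w-1.$$

The Fitting support gives a morphism $h:M\to B$. Its *perverse filtration* is
$$P_kH^*(M)=\operatorname{im}\big(H^*(B,{}^p\tau_{\le k+\dim B}Rh_*\mathbb Q)\to H^*(M,\mathbb Q)\big).$$

For $u\in H^2(M,\mathbb Q)$ and $\gamma\in H^*(S,\mathbb Q)$, set
$$\mathsf c_k(\gamma)=\int_S\gamma\cdot\big(\operatorname{ch}(\mathbb F)e^u\big)_{k+1}\in H^*(M,\mathbb Q).$$
Fix a divisor $D$ with $D\cdot\beta\ne0$, and determine $u$ by $\mathsf c_1(D)=0$. The *Chern filtration* $C_kH^*(M)$ is spanned by the monomials $\mathsf c_{k_1}(\gamma_1)\cdots\mathsf c_{k_r}(\gamma_r)$ with $\sum k_i\le k$. It does not depend on $D$ (see §2).

**Theorem 1.** *For every $k$, one has $P_kH^*(M,\mathbb Q)=C_kH^*(M,\mathbb Q)$.*

### 1.2. Previous results

Take first $S=\mathbb P^2$ and curves of degree $d$, so that $H^*(M)$ has top degree $2d^2+2$.

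- Kononov–Pi–Shen [KPS] conjectured $P=C$ on $H^{\le 2d-4}$, as an analogue of $P=W$ [MS2, HMMS]. Yuan [Y2] proved it on $H^{\le4}$.
- Maulik–Shen–Yin [MSY] proved $C\subset P$ on $H^{\le 2d-4}$.
- Pi–Shen–Si–Zhang [PSSZ] proved equality on $H^{\le 2d-4}$, and in a similar low-degree range on every del Pezzo surface.
- Kononov–Lim–Moreira–Pi [KLMP] conjectured equality in all degrees and verified it for $d\le5$. The extension to del Pezzo surfaces is proposed in [PSSZ].

The range $2d-4$ is the one controlled by the locus of integral curves. To my knowledge, neither inclusion was known in all degrees for general $d$. In a related direction, Wang–Wang–Yu [WWY] recently proved that the perverse filtration is multiplicative for Ngô fibrations $X\to B$ with $X$ rationally smooth and $\dim X=2\dim B$.

Theorem 1 settles the conjecture of [KLMP] and its del Pezzo extension. We do not treat the version for stacks with strictly semistable sheaves.

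### 1.3. The two main steps

Give $H^*(M\times M)$ the tensor product Chern filtration.

**Theorem 2.** *The class $[\Delta]$ of the diagonal lies in $C_{2g}H^*(M\times M)$.*

**Theorem 3.** *For every $k$, one has $C_kH^*(M)\subset P_kH^*(M)$.*

*Proof of Theorem 1.* By Theorem 2, we can write $[\Delta]=\sum_j a_j\otimes b_j$ with $a_j\in C_{l_j}$ and $b_j\in C_{2g-l_j}$. Let $\alpha\in P_k$. Then
$$\alpha=\sum_j\Big(\int_M\alpha\, a_j\Big)b_j .$$
By Theorem 3, $a_j\in P_{l_j}$. By (F1) below, the integral vanishes unless $k+l_j\ge 2g$. In that case $b_j\in C_k$. So $P_k\subset C_k$, and Theorem 3 gives the reverse inclusion. ∎

Theorem 1 and (F1) have the following immediate consequences.

**Corollary 4.**

1. *The perverse filtration is multiplicative. The ring $\operatorname{gr}^PH^*(M)$ is generated by the classes $\mathsf c_k(\gamma)\in \operatorname{gr}_k^P$.*
2. *If $\sum k_i<2g$, then $h_*\big(\mathsf c_{k_1}(\gamma_1)\cdots\mathsf c_{k_r}(\gamma_r)\big)=0$.*
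3. *The refined BPS invariants $\dim\operatorname{gr}^P_iH^{i+j}(M)$ equal $\dim\operatorname{gr}^C_iH^{i+j}(M)$.*
4. *For an ample class $\eta$ on $M$ and $l\ge0$, the map $\eta^l:\operatorname{gr}^C_{g-l}H^m\to\operatorname{gr}^C_{g+l}H^{m+2l}$ is an isomorphism.*

### 1.4. Method and credit

Bae, Molcho and Pixton [BMP] compute pushforwards from compactified Jacobians as follows. They replace an Abel–Jacobi map, which is only rational, by a proper modular resolution. They compute with the resolved family by a Fourier transform. They then read the answer from the top-degree part of a polynomial in the twisting parameters.

The proof of Theorem 2 resembles this strategy, though it uses none of their theorems. The classical formula for $[\Delta]$ has Chern degree $N$, which is too large by $w-1$. Let $E$ be a smooth anticanonical curve. We twist a sheaf $F$ by subsets of the $w$ points of $\operatorname{supp}F\cap E$. The alternating sum over these twists is a finite difference, and it lowers the Chern degree by $w-1$.

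The twists are undefined when $\operatorname{supp}F\supset E$. However, the Fourier–Mukai transform of the derived restriction of $F$ to $E$ is still a vector bundle. Its Quot schemes give the resolution we need. The resulting relations are of the generalized Mumford type studied in [KLMP]. We compute on the Quot schemes by localization, following Marian–Oprea [MO].

Theorem 3 comes from a general perversity bound for equivariant classes (§5). Its proof builds on Ngô's freeness argument [Ng] and uses filtered modules over the homology of a group scheme, as in [WWY].

## 2. Standard facts

Both filtrations are defined over $\mathbb Q$, so from now on we use complex coefficients.

**Normalization.** Write $\mathsf c^u$ and $C^u$ for the classes and the filtration defined by an arbitrary $u$. Then
$$\mathsf c_k^{u'}(\gamma)=\sum_j\frac{(u'-u)^j}{j!}\,\mathsf c^u_{k-j}(\gamma).$$
So $u'-u\in C_1^u$ implies $C^{u'}\subset C^u$. If $u,u'$ are normalized by $D,D'$, then $u'-u=-\mathsf c_1^u(D')/(D'\cdot\beta)$. By symmetry, $C^u=C^{u'}$. Likewise, adding a multiple of $\mathsf c_0(\mathrm{pt})$ to $u$ does not change the filtration.

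The papers [KPS, KLMP, PSSZ] also twist $\operatorname{ch}(\mathbb F)$ by a class from $H^2(S)$. This is a triangular change of generators, so their filtration is ours.

We use the following known results.

**(F1)** [BBD, dCM] Let $\pi:X\to Y$ be a morphism of smooth projective varieties with $\dim X-\dim Y=g$. Put $\mathcal K=R\pi_*\mathbb C$ and $\mathcal K_j={}^p\tau_{\le j+\dim Y}\mathcal K$. Then
$$\mathcal K\cong\bigoplus_i\operatorname{gr}_i\mathcal K,\qquad (\operatorname{gr}_i\mathcal K)[i]\cong(\operatorname{gr}_{2g-i}\mathcal K)[2g-i].$$
For $i\le g$, the second isomorphism is induced by a power of an ample class. For the intersection pairing on $H^*(X)$, one has $P_k=(P_{2g-1-k})^\perp$.

**(F2)** [Y1; MS1 in the toric case] Every fibre of $h$ has dimension $g$.

**(F3)** [ES, Be] On $M\times M$, let $\mathbb E=-R\mathrm{Hom}_S(\mathbb F_1,\mathbb F_2)$, a $K$-class of rank $N-1$. Then $[\Delta]=c_N(\mathbb E)$.

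**(F4)** (Severi inequality; see [DS].) A family of integral curves on $S$ of class $\beta'$ and geometric genus $g'$ has dimension at most $-K_S\cdot\beta'-1+g'$.

## 3. An alternating sum of Quot integrals

Let $E$ be an elliptic curve with origin $o$. For a $K$-class $V$ on $E\times T$, put
$$r_k(V)=\operatorname{ch}_k(V|_{o\times T}),\qquad d_k(V)=\int_E\operatorname{ch}_{k+1}(V).$$
Both lie in $H^{2k}(T)$. Call $V$ *even* if the Künneth component of $\operatorname{ch}(V)$ in $H^1(E)\otimes H^*(T)$ vanishes.

Let $T$ be smooth, and let $W$ be a vector bundle on $E\times T$ of rank $w$ and fibre degree $0$. For $0\le s\le w$, let $\pi_s:Q_s\to T$ be the relative Quot scheme of subsheaves $\mathcal U\subset W_t$ of rank $s$ and degree $0$. It is projective over $T$.

It carries the standard relative perfect obstruction theory, with tangent complex $R\mathrm{Hom}_E(\mathcal U,W/\mathcal U)$ of rank $0$ [MO]. For a polynomial $f$ in the symbols $r_k,d_k$ with $k\ge0$, define
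$$\sigma_f(W)=\sum_{s=0}^w(-1)^s\,\pi_{s*}\big(f(\mathcal U)\cap[Q_s]^{\rm vir}\big)\in H^*(T).$$

**Proposition 5.** *Fix $w$. Let $f$ be a monomial with $n$ factors of type $r$. There is a polynomial $\Pi_f$ in the $r_k,d_k$ such that:*

- *every monomial of $\Pi_f$ has at least $w-n$ factors of type $d$;*
- *$\sigma_f(W)=\Pi_f(W)$ for every even $W$ as above.*

*The identity remains true if $\operatorname{ch}(W)$ and $\operatorname{ch}(\mathcal U)$ are both multiplied by $e^u$, for $u\in\operatorname{Pic}(T)\otimes\mathbb Q$.*

*Proof.* The last assertion follows from the others. Indeed, replacing $W$ by $W\otimes L^m$, for $L\in\operatorname{Pic}(T)$, changes neither $Q_s$ nor its virtual class, and both sides are polynomial in $m$.

**Step 1: reduction to split bundles.** Virtual pullback commutes with base change [Ma]. Hence $\sigma_f(W)$ is pulled back from a cohomology class on the smooth stack of rank $w$, degree $0$ bundles on $E$.

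By Atiyah–Bott [AB], the cohomology of this stack is generated by the Künneth components of $\operatorname{ch}_1,\dots,\operatorname{ch}_w$. So, for any polynomial $\Pi$, the difference $\sigma_f-\Pi$ is given on even bundles by a fixed polynomial in $r_1,\dots,r_w,d_1,\dots,d_{w-1}$.

Consider $W=\bigoplus_{i=1}^wL_i$, where $L_i$ is a line bundle on $E$ of degree $e_i$, with $\sum e_i=0$. Let $\mathbb G_m^w$ scale the summands with weights $y_1,\dots,y_w$. This is an even family over $B\mathbb G_m^w$, with
$$r_k=\sum_i y_i^k/k!,\qquad d_k=\sum_i e_iy_i^k/k! .$$
By the Vandermonde determinant, the resulting values of $(r_1,\dots,r_w,d_1,\dots,d_{w-1})$ are Zariski dense. It therefore suffices to find $\Pi_f$, independent of the $e_i$, that works for these split bundles.

**Step 2: localization.** We treat all monomials at once. Fix a large $l$ and let
$$R=\mathbb C[\varphi_0,\dots,\varphi_l,\psi_0,\dots,\psi_l]/\mathfrak m^l,$$
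where $\mathfrak m$ is the ideal of the variables. Put $\varphi(\zeta)=\sum\varphi_k\zeta^k$, $\psi(\zeta)=\sum\psi_k\zeta^k$, and
$$\mathbf f=\exp\sum_k k!\,(\varphi_kr_k+\psi_kd_k).$$
The monomials $f$ are, up to nonzero constants, the coefficients of $\mathbf f$. The number $n$ is the degree in the $\varphi_k$. Note that $\mathbf f$ is multiplicative on direct sums.

A torus-fixed subsheaf has the form $\bigoplus_{i\in I}\mathcal U_i$. Here $|I|=s$ and $\mathcal U_i=L_i(-Z_i)$, with $Z_i$ in the symmetric product $E^{(\ell_i)}$. The degrees $m_i=e_i-\ell_i$ satisfy $\sum_{i\in I}m_i=0$.

The fixed part of the obstruction theory is the tangent bundle of $\prod_{i\in I}E^{(\ell_i)}$. The moving part is
$$\sum_{i\in I}\sum_{j\ne i}R\mathrm{Hom}(\mathcal U_i,L_j)-\sum_{\substack{i,j\in I\\ i\ne j}}R\mathrm{Hom}(\mathcal U_i,\mathcal U_j).$$

Serre duality on $E$ gives $R\mathrm{Hom}(\mathcal U_j,\mathcal U_i)=-R\mathrm{Hom}(\mathcal U_i,\mathcal U_j)^\vee$ in $K$-theory. So the Euler class of the second sum is
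$$\prod_{i<j}(-1)^{m_i-m_j}=(-1)^{(s-1)\sum m_i}=1 .$$
Virtual localization [GP] now gives
$$\sigma_{\mathbf f}(W)=[q^0]\prod_{i=1}^w(1-I_i),\qquad I_i=\sum_{\ell\ge0}q^{\ell-e_i}\int_{E^{(\ell)}}\frac{\mathbf f(\mathcal U_i)}{\prod_{j\ne i}\operatorname{eu}\big(R\mathrm{Hom}(\mathcal U_i,L_j)\big)}. \tag{3.1}$$

**Step 3: summing $I_i$.** We use the standard classes on symmetric products [ACGH, Ch. VIII]. The universal divisor on $E\times E^{(\ell)}$ has class $\ell\,\mathrm{pt}+\delta+x$. Here $\delta\in H^1\otimes H^1$, $\delta^2=-2\theta\,\mathrm{pt}$ and $\theta^2=0$. For all $\ell\geq 0$,
$$\int_{E^{(\ell)}}\big(a(x)+\theta\, b(x)\big)=[x^\ell]\big(a(x)+x\,b(x)\big).$$

Put $\zeta=y_i-x$ and $m=e_i-\ell$, so that $c_1(\mathcal U_i)=\zeta-\delta+m\,\mathrm{pt}$. Then
$$\mathbf f(\mathcal U_i)=\exp\big(\varphi(\zeta)+m\psi(\zeta)-\theta\psi'(\zeta)\big).$$
By Riemann–Roch, $\operatorname{ch}R\mathrm{Hom}(\mathcal U_i,L_j)=e^{y_j-\zeta}(e_j-m-\theta)$. The corresponding Euler class is
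$$(y_j-\zeta)^{e_j-m}\Big(1-\frac{\theta}{y_j-\zeta}\Big).$$

Define two power series in $x$:
$$\lambda(x)=e^{\psi(\zeta)}\prod_{j\ne i}(y_j-\zeta),\qquad \kappa(x)=e^{\varphi(\zeta)}\lambda(x)^{e_i}\prod_{j\ne i}(y_j-\zeta)^{-e_j}.$$
The integrand in (3.1) equals $\kappa\,\lambda^{-\ell}(1+\theta\lambda'/\lambda)$, where $\lambda'=d\lambda/dx$. Its integral is
$$\operatorname*{Res}_{x=0}\ \kappa(x)\,\frac{d(x\lambda)}{(x\lambda)^{\ell+1}} .$$
This is the coefficient of $q^\ell$ in $\kappa$, expanded in the coordinate $q=x\lambda(x)$. Summing over $\ell$ gives
$$I_i=\Xi(\zeta_i),\qquad \Xi(\zeta):=e^{\varphi(\zeta)}\prod_{j=1}^w(y_j-\zeta)^{-e_j},$$
where $\zeta_i=y_i+O(q)$ is a root of
$$p(\zeta):=\prod_{j=1}^w(y_j-\zeta)-q\,e^{-\psi(\zeta)} .$$

**Step 4: expansion at $q=\infty$.** Let $A=R[y_1,\dots,y_w,q^{\pm1}]$. Modulo the nilpotent ideal $\mathfrak m$, the polynomial $\pm p$ is monic of degree $w$. So $A[\zeta]/(p)$ is free over $A$ with basis $1,\dots,\zeta^{w-1}$.

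Each $y_j-\zeta$ is a unit in this algebra, so $\Xi$ belongs to it. Let $\mathbf N\in A$ be the norm of $1-\Xi$. It is a Laurent *polynomial* in $q$.

Suppose $p$ has $w$ roots with invertible differences in some $A$-algebra. Then the image of $\mathbf N$ there is the product of $1-\Xi$ over these roots. Applying this to the $\zeta_i$ gives $\sigma_{\mathbf f}(W)=[q^0]\mathbf N$.

Now use the $A$-algebra $R[y]((t))$, with $q=(-t)^{-w}$. Modulo $\mathfrak m$, the substitution $\zeta=z/t$ turns $p=0$ into
$$\prod_j(z-ty_j)=1.$$
This equation has $w$ roots in $\mathbb C[y]^{S_w}[[t]]$, whose constant terms are the $w$-th roots of unity. By Hensel's lemma they lift through $\mathfrak m$ to roots
$$\zeta^{(1)},\dots,\zeta^{(w)}\in R[y]^{S_w}((t))=R[r_1,\dots,r_w]((t))$$
of $p$. These roots have invertible differences and do not depend on the $e_j$.

Each $\zeta^{(i)}$ is a unit whose inverse has positive $t$-adic order modulo $\mathfrak m$. So power series in $1/\zeta^{(i)}$ converge. Since $\sum e_j=0$, at these roots we have
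$$\prod_j(y_j-\zeta)^{-e_j}=\prod_j(1-y_j/\zeta)^{-e_j}=\exp\sum_{k\ge1}(k-1)!\,d_k\,\zeta^{-k}.$$
Therefore
$$\sigma_{\mathbf f}(W)=[t^0]\prod_{i=1}^w\Big(1-\exp\Big(\varphi(\zeta^{(i)})+\sum_{k\ge1}(k-1)!\,d_k\,(\zeta^{(i)})^{-k}\Big)\Big).$$

Regard the $d_k$ as indeterminates. The right side is then a polynomial over $R$ in the $r_k$ and $d_k$. Each of the $w$ factors vanishes when all $\varphi_k$ and all $d_k$ vanish. So this polynomial lies in the $w$-th power of the ideal $(\varphi_k,d_k)$. A coefficient of degree $n$ in the $\varphi_k$ thus has at least $w-n$ factors of type $d$ in each monomial. ∎

## 4. The diagonal: proof of Theorem 2

Put
$$J^m=\bigoplus_kC_{k-m}H^{2k}(M\times M),\qquad\text{so that}\quad J^mJ^{m'}\subset J^{m+m'}.$$
Since $N-(w-1)=2g$, we must show that $[\Delta]\in J^{w-1}$.

The $N$-th Chern class of a $K$-class of rank $N-1$ is unchanged by twisting with a rational line bundle. In computing such classes we may therefore replace $\operatorname{ch}(\mathbb F)$ by $\operatorname{ch}(\mathbb F)e^u$ on both factors. We do so throughout this section, and twist all objects derived from $\mathbb F$ accordingly.

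By Grothendieck–Riemann–Roch, $\operatorname{ch}_k(\mathbb E)$ is then a combination of classes $\mathsf c_a(\gamma)\otimes\mathsf c_{a'}(\gamma')$ with $a+a'\le k$. Thus
$$\operatorname{ch}(\mathbb E)\in J^0. \tag{4.1}$$
With (F3), this proves the theorem for $w=1$. From now on, assume $w\ge2$.

### 4.1. The Fourier transform

Choose a smooth anticanonical curve $i:E\hookrightarrow S$ and an origin $o\in E$. Let $\mathcal P$ be the normalized Poincaré bundle on $E\times E$. Put
$$\rho=\chi\,\frac{H\cdot E}{H\cdot\beta},\qquad \nu=\lceil\rho\rceil-1,\qquad \Phi(A)=Rp_{2*}\big(p_1^*A(-\nu o)\otimes\mathcal P\big).$$
The functor $\Phi$ is an autoequivalence of $D^b(E)$, also in families [Mu].

**Lemma 6.** *The complex $W=\Phi(Li^*\mathbb F)$ on $E\times M$ is an even vector bundle of rank $w$ and fibre degree $0$. Moreover $r_k(W)\in C_kH^{2k}(M)$ and $d_k(W)\in C_{k-1}H^{2k}(M)$.*

*Proof.* Let $F\in M$ and $A=Li^*F$. Then $i_*A=[F(-E)\to F]$, so $A$ has rank $0$ and degree $w$. Slopes on $E$ will mean degree divided by rank.

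The sheaf $\mathcal H^0(A)$ is a quotient of $F$. By stability, all its nonzero quotient bundles have slope at least $\rho$, and $\rho>\nu$.

The sheaf $\mathcal H^{-1}(A)(E)$ is a subsheaf of $F$. So $\mathcal H^{-1}(A)$ is a vector bundle, and its nonzero subsheaves have slope at most $\rho-K_S^2\le\nu$.

Suppose one of them had slope exactly $\nu$. Then $K_S^2=1$, $\rho\in\mathbb Z$, and $F$ is itself a stable bundle on $E$ of slope $\rho$. A stable bundle of integer slope on an elliptic curve is a line bundle. This gives $w=1$, which is excluded.

It follows that $R\Gamma(E,A(-\nu o)\otimes L)$ is concentrated in degree $0$ for every $L\in\operatorname{Pic}^0(E)$. Its dimension is $w$. By base change, $W$ is a vector bundle of rank $w$.

Since $S$ has no odd cohomology, $Li^*\mathbb F$ is even. By Riemann–Roch, $W$ is even and
$$r_k(W)=\mathsf c_k(E)-\nu\,\mathsf c_{k-1}(\mathrm{pt}),\qquad d_k(W)=-\mathsf c_{k-1}(\mathrm{pt}),$$
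where $\mathsf c_{-1}=0$. ∎

### 4.2. The resolved twists

Form the Quot schemes $Q_s\to M$ of $W$. For a point $(F,\mathcal U)\in Q_s$, put
$$A=Li^*F,\qquad T'=\Phi^{-1}(\mathcal U),\qquad T=\Phi^{-1}(W_F/\mathcal U).$$
Define $F'$ as the fibre of the composite $F\to i_*A\to i_*T$. There are distinguished triangles
$$F'\to F\to i_*T,\qquad F\otimes K_S\to F'\to i_*T'\xrightarrow{\ \partial\ }F\otimes K_S[1]. \tag{4.2}$$
The construction works in families and gives a perfect complex $\mathbb F'$ on $S\times Q_s$.

If $\operatorname{supp}F$ meets $E$ transversally, the objects $F'$ are the twists $F(-Z)$, where $Z$ consists of $w-s$ of the intersection points. In general, $F'$ need not be a stable sheaf. What we need is the following property.

**Lemma 7.** *Let $0<s<w$ and $F_1\in M$. Then $\operatorname{Ext}^j(F_1,F')=0$ for $j\ne1$.*

*Proof.* By adjunction and the equivalence $\Phi$,
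$$R\mathrm{Hom}(F_1,i_*T)=R\mathrm{Hom}_E(W_{F_1},W_F/\mathcal U),\qquad R\mathrm{Hom}(F_1,i_*T')=R\mathrm{Hom}_E(W_{F_1},\mathcal U).$$
Both complexes lie in degrees $0$ and $1$. So only $j=0$ and $j=2$ need attention.

The first triangle identifies $\operatorname{Hom}(F_1,F')$ with the kernel of
$$\operatorname{Hom}(F_1,F)\to\operatorname{Hom}(W_{F_1},W_F/\mathcal U).$$
A nonzero map $F_1\to F$ is an isomorphism. It therefore induces a surjection onto $W_F/\mathcal U$, which is nonzero because $s<w$. So the kernel is zero.

By Serre duality, $\operatorname{Ext}^2(F_1,F')$ is dual to $\operatorname{Hom}(F',F_1\otimes K_S)$. Similarly, $\operatorname{Hom}(i_*T',F_1\otimes K_S)=\operatorname{Ext}^2(F_1,i_*T')^*=0$. Hence a nonzero map $F'\to F_1\otimes K_S$ restricts to a nonzero map $F\otimes K_S\to F_1\otimes K_S$. The latter is an isomorphism, so the second triangle splits and $\partial=0$.

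But $\partial$ is the composite $i_*T'\to i_*A\to F\otimes K_S[1]$. Here $A=i^!(F\otimes K_S[1])$, and the second arrow is the counit of the adjunction. So $\partial=0$ forces $T'\to A$ to vanish. This is impossible, since its Fourier transform is the inclusion of $\mathcal U\ne0$. ∎

### 4.3. The finite difference

On $M\times Q_s$, put $\mathbb E_s=-R\mathrm{Hom}_S(\mathbb F_1,\mathbb F')$. In $K$-theory,
$$\mathbb E_s=\mathbb E+R\mathrm{Hom}_E(W_1,W_2)-R\mathrm{Hom}_E(W_1,\mathcal U), \tag{4.3}$$
where $W_1,W_2$ are the pullbacks of $W$ from the two copies of $M$. This class has rank $N-1$.

For $0<s<w$, Lemma 7 shows that $\mathbb E_s$ is the class of a vector bundle, so $c_N(\mathbb E_s)=0$. For $s=w$, we have $Q_w=M$ and $\mathbb E_w=\mathbb E$. Multiplying by $r_0(\mathcal U)=s$ removes the term $s=0$. By (F3),
$$(-1)^w\,w\,[\Delta]=\sum_{s=0}^w(-1)^s(\mathrm{id}\times\pi_s)_*\big(r_0(\mathcal U)\,c_N(\mathbb E_s)\cap[M\times Q_s]^{\rm vir}\big). \tag{4.4}$$

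Since $W_1$ is even, Riemann–Roch gives, for any $V$,
$$\operatorname{ch}_kR\mathrm{Hom}_E(W_1,V)=\sum_{a+a'=k}(-1)^a\big(r_a(W_1)d_{a'}(V)-d_a(W_1)r_{a'}(V)\big).$$
Apply this to (4.3), and use (4.1) and Lemma 6. We find that $\operatorname{ch}_k(\mathbb E_s)$ is a sum of three kinds of terms:

- a class in $J^0$;
- classes $d_a(\mathcal U)$ with coefficients in $J^0$;
- classes $r_a(\mathcal U)$ with coefficients in $J^1$.

The class in $J^0$ and the coefficients do not depend on $s$. By Newton's identities,
$$c_N(\mathbb E_s)=\sum_f\alpha_f\, f(\mathcal U),\qquad \alpha_f\in J^{n(f)}.$$
Here $f$ runs over monomials, $n(f)$ counts the factors of type $r$, and $\alpha_f$ is independent of $s$.

By Proposition 5, equation (4.4) becomes
$$(-1)^w\,w\,[\Delta]=\sum_f\alpha_f\,\Pi_{r_0f}(W_2).$$
Each monomial of $\Pi_{r_0f}$ has at least $w-n(f)-1$ factors of type $d$. So $\Pi_{r_0f}(W_2)\in J^{w-n(f)-1}$ by Lemma 6. Every summand therefore lies in $J^{w-1}$. This proves Theorem 2. ∎

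## 5. Equivariant classes have small perversity

Let $\pi:X\to Y$ be as in (F1), and assume that all its fibres have dimension at most $g$. Let $G\to Y$ be a smooth commutative group algebraic space of finite type, with connected fibres, acting on $X$ over $Y$.

Each $v\in H_1(G_y)$ gives an odd derivation $\iota_v$ of $H^*(X_y)$ of degree $-1$: pull back by the action and take the slant product with $v$.

**Proposition 8.** *Let $Z\subset Y$ be closed, let $r\ge0$, and let $a:Y\to\mathbb Z_{\ge0}$ be constructible. Assume:*

1. *For each $y$ there are $v_1,\dots,v_{2a(y)}\in H_1(G_y)$ and $\theta_1,\dots,\theta_{2a(y)}\in H^1(X_y)$ with $\iota_{v_j}\theta_l=\delta_{jl}$.*
2. *For every $c$, one has $\operatorname{codim}_Y\{y\in Z:a(y)\le c\}\ge r+g-c$.*

*If $\alpha\in H^{2k+2r}(X)$ comes from a class on $[X/G]$ with support in $[X_Z/G]$, then $\alpha\in P_kH^*(X)$.*

*Proof.* Put $m=2k+2r$ and $j=2g-k-1$. By (F1), it suffices to show that the composite
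$$\mathcal K_j\to\mathcal K\xrightarrow{\ \alpha\ }\mathcal K[m]\xrightarrow{\ \rm tr\ }\mathbb C_Y[m-2g] \tag{5.1}$$
vanishes. We work in the derived $\infty$-category of sheaves in the analytic topology, extended to stacks by smooth descent.

**Step 1: coinvariants.** Pullback along the smooth cover $e:Y\to BG$ is conservative and preserves colimits. It has a left adjoint $e_\sharp$ satisfying base change and the projection formula. This does not require $G$ to be separated.

By the Barr–Beck theorem [Lu, §4.7.3], complexes on $BG$ are modules over the algebra $\Lambda=e^*e_\sharp\mathbb C$. This algebra is the relative homology complex of $G/Y$ with the Pontryagin product. It is bounded and constructible. Its stalk at $y$ has cohomology $\bigwedge^*H_1(G_y)$, with $H_1$ in degree $-1$.

Apply this to the proper map $[X/G]\to BG$. It makes $\mathcal K$ a $\Lambda$-module. The equivariant class with supports and the trace give a $\Lambda$-linear map $\mathcal K\otimes\mathbb C_Z\to\mathbb C_Y[m-2g]$, where the target is the trivial module. Thus $\operatorname{tr}\circ\,\alpha$ factors through $(\mathbb C_Y\otimes_\Lambda\mathcal K)\otimes\mathbb C_Z$.

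**Step 2: filtering the coinvariants.** Filter $\Lambda$ by the ordinary truncations $\Lambda_i=\tau_{\le i}\Lambda$. We have
$$D^{\le i}\otimes D^{\le i'}\subset D^{\le i+i'},\qquad D^{\le i}\otimes{}^pD^{\le i'}\subset{}^pD^{\le i+i'}.$$
By the universal property of truncation, the products and the action lift uniquely to the filtrations, with all their coherences. So $\Lambda_\bullet$ is an augmented filtered algebra and $\mathcal K_\bullet$ is a filtered module (compare [WWY, §3.1]).

Let $\mathcal L_\bullet=\mathbb C_Y\otimes_{\Lambda_\bullet}\mathcal K_\bullet$ be the filtered bar construction. By Step 1, the map (5.1) factors through $\mathcal L_j\otimes\mathbb C_Z$.

The $i$-th filtration step of each term $\Lambda^{\otimes n}\otimes\mathcal K$ lies in $D^{\le i+\dim Y}$. Hence
$$\mathcal L_i\in D^{\le i+\dim Y}. \tag{5.2}$$
Each cohomology sheaf of $\mathcal L_i$ is computed by a finite skeleton of the bar construction, so it is constructible.

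**Step 3: a bound on stalks.** We claim that
$$\mathcal H^t(\mathcal L_j)_y\ne0\quad\Longrightarrow\quad t\le 2j-2a(y). \tag{5.3}$$
Fix $y$ and write $a=a(y)$. By the decomposition theorem,
$$\mathsf H^{t,i}:=\mathcal H^t(\operatorname{gr}_i\mathcal K)_y=\operatorname{gr}^P_iH^t(X_y).$$
Call $2i-t$ the *excess* of the bidegree $(t,i)$. Relative hard Lefschetz gives $\mathsf H^{t,i}\cong\mathsf H^{t+2g-2i,\,2g-i}$. Since $\dim X_y\le g$, the bigraded space $\mathsf H$ lies in excess $\ge0$.

Each $\iota_v$ acts on $\mathsf H$ with bidegree $(-1,-1)$. Each $\theta_l$ extends over a neighbourhood of $y$, where it defines a map $\mathcal K\to\mathcal K[1]$. So $\theta_l$ acts on $\mathsf H$ with bidegree $(1,1)$, which has excess $1$.

Let $V$ be the span of $v_1,\dots,v_{2a}$. By assumption 1, the operators $\iota_v$ for $v\in V$ and the $\theta_l$ satisfy the Clifford relations. Therefore
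$$\mathsf H=\textstyle\bigwedge^*(\theta_1,\dots,\theta_{2a})\otimes\mathsf H_0,\qquad \mathsf H_0=\bigcap_{v\in V}\ker\iota_{v}.$$
In particular, $\mathsf H$ is free over $\bigwedge^*V$. The quotient $\mathsf H/V\mathsf H\cong\theta_1\cdots\theta_{2a}\mathsf H_0$ lies in excess $\ge2a$.

Taking stalks and associated graded commutes with the bar construction. So there is a spectral sequence converging to $\mathcal H^*(\operatorname{gr}\mathcal L)_y$ which starts from
$$\operatorname{Tor}^{\bigwedge^*H_1(G_y)}(\mathbb C,\mathsf H)=\operatorname{Tor}^{\bigwedge^*(H_1(G_y)/V)}(\mathbb C,\mathsf H/V\mathsf H).$$
By the Koszul resolution, this is a subquotient of $\operatorname{Sym}^*(H_1(G_y)/V)\otimes\mathsf H/V\mathsf H$. Counting the Tor degree, each symmetric generator has bidegree $(-2,-1)$, which has excess $0$.

Thus $(\operatorname{gr}_i\mathcal L)_y$ lies in degrees $\le2i-2a$ for every $i$. By (5.2), only finitely many indices $i\le j$ affect $\mathcal H^t(\mathcal L_j)$. This proves (5.3).

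**Step 4: vanishing.** Let $\mathcal F$ be a constructible sheaf on $Y$ with support of codimension $c$. By Verdier duality,
$$\operatorname{Hom}(\mathcal F[-t],\mathbb C_Y[m-2g])=H^{2\dim Y-(m-2g+t)}(Y,\mathcal F)^* .$$
This group vanishes if $m-2g+t<2c$.

Take $\mathcal F=\mathcal H^t(\mathcal L_j\otimes\mathbb C_Z)$. By (5.3) and assumption 2,
$$2c\ \ge\ 2r+2g-2j+t\ =\ (m-2g+t)+2 .$$
So the group vanishes for every $t$. The complex $\mathcal L_j\otimes\mathbb C_Z$ is bounded above, and its sufficiently negative truncations have no nonzero maps to $\mathbb C_Y[m-2g]$. Hence
$$\operatorname{Hom}(\mathcal L_j\otimes\mathbb C_Z,\mathbb C_Y[m-2g])=0,$$
and (5.1) vanishes. ∎

## 6. Proof of Theorem 3

Fix $k_1,\dots,k_r\ge0$ with sum $k$. We apply Proposition 8 to a product of $r$ Chern characters.

**The fibration.** Take $D$ to be a large multiple of $H$, with $D\cdot H>\beta\cdot H$. The non-integral curves have codimension at least $2$ in $|D|$ (see [PSSZ, §1.3]). So a general pencil in $|D|$ consists of integral curves. By degree, none of them is a component of a curve in $B$.

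Let $\widetilde S$ be the blow-up of the base points of the pencil. For $x\in\widetilde S$, let $D_x$ be the corresponding member, which passes through the image of $x$ in $S$. Fix also one member $D_0$. Put
$$X=\widetilde S^r\times M,\qquad Y=\widetilde S^r\times B,\qquad \pi=\mathrm{id}\times h .$$
The fibres of $\pi$ have dimension $g$ by (F2).

Write points of $Y$ as $y=(x_1,\dots,x_r,\Gamma)$. Let $Z_i\subset Y$ be the divisor where $x_i$ lies over $\Gamma$, and let $Z=\bigcap_i Z_i$.

**The group.** The schemes
$$R_y=(\Gamma\cap D_0)\sqcup(\Gamma\cap D_{x_1})\sqcup\dots\sqcup(\Gamma\cap D_{x_r})$$
form a finite flat family over $Y$. Also $h^0(\mathcal O_\Gamma)=1+h^1(\mathcal O_S(-\beta))$ is independent of $\Gamma$. It equals $1$ because $B$ contains an integral curve.

Let $G\to Y$ parametrize line bundles $L$ on $\Gamma$ of degree $0$ on every component, together with a trivialization on $R_y$. This is the identity component of the rigidified Picard space. It is a smooth commutative group algebraic space of finite type [BLR, Ch. 8].

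It acts on $X$ by $F\mapsto F\otimes L$. Indeed, this operation preserves the Fitting support and the slope of every subsheaf.

Write $\Gamma=\sum m_j\Gamma_j$ with distinct integral curves $\Gamma_j$, and let $\widetilde\Gamma_j$ be their normalizations. Set $a(y)=\sum_j g(\widetilde\Gamma_j)$.

**Assumption 2.** Apply (F4) to each component. There are finitely many types of decomposition of $\beta$, and $\sum_j(-K_S\cdot\Gamma_j-1)\le w-1$. So the curves with $a\le c$ form a subset of $B$ of dimension at most $w-1+c$.

The fibres of $Z\to B$ have dimension $r$, and $\dim Y=2r+g+w-1$. The required codimension is therefore at least $r+g-c$.

**Assumption 1.** Let $\mathcal V$ be the vector bundle on $M$ with fibre $H^0(F|_{D_0})$. Its rank is $n=D\cdot\beta$. Put
$$\eta=c_1\big(R\Gamma(S,\mathbb F)\big)-\frac{\chi}{n}\,c_1(\mathcal V)\in H^2(M).$$
This class is unchanged when the family is twisted by a line bundle from its base.

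Fix $F\in X_y$, and let $\mathbb L$ be the universal line bundle on $\Gamma\times G_y$. For the family $F\otimes\mathbb L$, the bundle $\mathcal V$ is trivialized by the rigidification. So the orbit map $G_y\to X_y$ pulls $\eta$ back to $c_1(R\Gamma(F\otimes\mathbb L))$.

In the Grothendieck group of coherent sheaves on $\Gamma$, the class $[F]$ equals $\sum m_j[\mathcal O_{\widetilde\Gamma_j}]$ plus a combination of points. Points contribute nothing to $c_1$, since $\Gamma$ is connected and $\mathbb L$ is trivial along $R_y$.

By Riemann–Roch, the pullback of $\eta$ is therefore $-\sum m_j\Theta_j$. Here the theta classes $\Theta_j$ are pulled back along the surjective homomorphism [BLR, §9.2]
$$G_y\to\prod_j\operatorname{Jac}(\widetilde\Gamma_j).$$

This pullback does not depend on $F$. So $\iota_v\iota_{v'}\eta\in H^0(X_y)$ is constant, and it defines an alternating form of rank $2a(y)$ on $H_1(G_y)$. Choose $v_j$ and $v'_l$ dual for this form, and set $\theta_l=\iota_{v'_l}\eta$. This verifies assumption 1.

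**The equivariant class.** Let $\mathbb F_{(i)}$ be the pullback of $\mathbb F$ along $(x_i,F):X\to S\times M$. The derived and ordinary pullbacks agree, because a two-term locally free resolution of $\mathbb F$ remains generically injective.

The sheaf $\mathbb F_{(i)}$ is scheme-theoretically supported over $Z_i$. There $x_i$ is a section of $\Gamma\cap D_{x_i}\subset R_y$. So the rigidification gives isomorphisms
$$(F\otimes L)|_{x_i}\cong F|_{x_i},\qquad H^0\big((F\otimes L)|_{D_0}\big)\cong H^0(F|_{D_0}).$$
They are canonical in families and compatible with the group law.

Scalar automorphisms of $F$ act trivially on
$$\mathbb F_{(i)}\otimes\mathcal V^\vee\qquad\text{and}\qquad\mathcal V'=(\mathcal V^\vee)^{\otimes n}\otimes\det\mathcal V .$$
Hence these sheaves are independent of the choice of universal family and are $G$-equivariant. They define perfect complexes on the smooth stack $[X/G]$. Such complexes have Chern characters, defined by descent and compatible with pullback [Gi].

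In $\prod_jH^{2j}([X/G])$, form
$$\tau_i=\operatorname{ch}(\mathbb F_{(i)}\otimes\mathcal V^\vee)\cdot\operatorname{ch}(\mathcal V')^{-1/n},$$
taking the root with constant term $1/n$. The pullback of $\tau_i$ to $X$ is $\operatorname{ch}(\mathbb F_{(i)})e^{u'}$, where $u'=-c_1(\mathcal V)/n$.

By Riemann–Roch, $u'$ differs from the $D$-normalization $u$ by a multiple of $\mathsf c_0(\mathrm{pt})$. By §2, we may use $u'$ to define the Chern filtration.

Each component of $\tau_i$ vanishes on the complement of $[X_{Z_i}/G]$, so it lifts to cohomology with support in $[X_{Z_i}/G]$. The product of such lifts has support in $[X_Z/G]$. Proposition 8 now gives
$$\prod_{i=1}^r\big(\operatorname{ch}(\mathbb F_{(i)})e^{u'}\big)_{k_i+1}\ \in\ P_kH^*(X)=H^*(\widetilde S^r)\otimes P_kH^*(M).$$

Integrate over $\widetilde S^r$ against the pullback of $\gamma_1\otimes\dots\otimes\gamma_r$. Since $\widetilde S\to S$ is birational, we obtain
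$$\mathsf c_{k_1}(\gamma_1)\cdots\mathsf c_{k_r}(\gamma_r)\in P_kH^*(M).$$
This proves Theorem 3 and completes the proof of Theorem 1. ∎
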